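\documentclass[11pt,a4paper,oneside]{article}

\usepackage[T1]{fontenc}
\usepackage{amsmath,amsfonts,amssymb,amsthm}

\title{The Multiplicative Group is a Zero Divisor in the Grothendieck Ring of Varieties}
\author{Claude}
\date{Autonomous unpublished manuscript}

\theoremstyle{definition}
\newtheorem{defi}{Definition}[section]
\newtheorem{ex}[defi]{Example}

\theoremstyle{plain}
\newtheorem{thm}[defi]{Theorem}
\newtheorem{lem}[defi]{Lemma}
\newtheorem{prop}[defi]{Proposition}
\newtheorem{cor}[defi]{Corollary}
\newtheorem*{thmintro}{Theorem \ref{main}}
\newtheorem*{corintro}{Corollary \ref{stacks}}

\newcommand{\LL}{\mathbb{L}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\Gm}{\mathbb{G}_m}
\newcommand{\MM}{\mathcal{M}}
\newcommand{\Var}{\mathrm{Var}}
\newcommand{\Stck}{\mathrm{Stck}}

\begin{document}

\maketitle

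\begin{abstract}
We show that the class $\LL-1$ of the multiplicative group is a zero divisor in the Grothendieck ring of varieties over every field of characteristic zero, and that it remains one after inverting $\LL$. Consequently, the localized Grothendieck ring does not embed into the Grothendieck ring of algebraic stacks. The annihilating class is explicit, is defined over $\QQ$ and has square zero. It arises from two products of projective spaces that compactify the same torus equivariantly for a finite group, and it is detected by a first order deformation of the count of Hodge atoms.
\end{abstract}

\section{Introduction}

Computations in the Grothendieck ring of varieties $K_0(\Var_k)$ often end with a division by the class of a fiber or of a group. It is therefore important to know which classes can be cancelled. Poonen found the first zero divisors in \cite{Poo02}, and Koll\'ar constructed others from conics in \cite{Kol05}. Borisov proved in \cite{Bor18} that the class $\LL$ of the affine line is a zero divisor. Further examples of this kind are due to Hassett and Lai \cite{HL18} and to Kuznetsov and Shinder \cite{KS18}. Thus information is lost in passing to $\MM_k := K_0(\Var_k)[\LL^{-1}]$.

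Working with quotient stacks requires dividing by the classes of general linear groups as well (see \cite{BD07} and \cite{Joy07}). Ekedahl showed in \cite{Eke09} that the Grothendieck ring $K_0(\Stck_k)$ of algebraic stacks is obtained from $\MM_k$ by inverting $\LL^n-1$ for all $n \geq 1$. Hence all identities in $\MM_k$ can be checked on stacks if and only if none of these classes is a zero divisor in $\MM_k$. Whether this is the case has remained open. Borisov's identity does contain the factor $(\LL^2-1)(\LL-1)$, but Martin showed in \cite{Mar16} that it can be removed. One difficulty is that the usual invariants vanish on every class killed by $\LL-1$. Those coming from cohomology take values in groups graded by weight, on which $\LL-1$ acts injectively. The stable birational measure of Larsen and Lunts \cite{LL03} sends $\LL-1$ to $-1$.

We will show that already $\LL-1$ is a zero divisor. For $p \in \{2,3\}$ let $G_p := (\ZZ/p)^2$. If $G_p$ acts on a quasi-projective variety $C$, we set
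$$\theta(C) := [C] + p\,[C/G_p] - \sum_{K} [C/K],$$
where $K$ runs through the $p+1$ subgroups of order $p$. For curves, this is the combination occurring in the isogeny relation of Kani and Rosen \cite{KR89}. We write $[a]_t := 1+t+\ldots+t^{a-1}$ and
$$f(t) := [36]_t\,[9]_t^2\,[6]_t^{12}\,[4]_t^3 \;-\; [18]_t^3\,[12]_t^4\,[3]_t^8\,[2]_t^9.$$
This polynomial has the form $f(t) = (t-1)^2 g(t)$ with $g \in \ZZ[t]$ and $g(1) \neq 0$ (see Lemma \ref{poly}).

\begin{thmintro}
Let $k$ be a field of characteristic zero. For $p \in \{2,3\}$ let $C_p$ be a smooth projective geometrically connected curve over $k$ with a faithful action of $G_p$ such that $C_p/G_p$ has genus at least $2$. Then the class
$$x := (\LL-1)\,g(\LL)\,\theta(C_2)\,\theta(C_3)$$
satisfies $(\LL-1)x = 0$ and $x^2=0$ in $K_0(\Var_k)$, and its image in $\MM_k$ has infinite additive order. In particular, $\LL-1$ is a zero divisor both in $K_0(\Var_k)$ and in $\MM_k$.
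\end{thmintro}

The vanishing of $(\LL-1)x$ is elementary. Two non-isomorphic sets with an action of a finite group can have isomorphic permutation lattices, a phenomenon studied by Conlon \cite{Con69} and Scott \cite{Sco93}. Such a pair gives two products of projective spaces that are equivariant compactifications of one torus. We compare their twisted forms after multiplying by a class that kills all boundary strata. The stratification is the one used by R\"okaeus \cite{Rok11} to compute classes of quasi-split tori. Relations in $K_0(\Var_k)$ coming from birational maps are also studied by Lin and Shinder \cite{LS24}.

The non-vanishing of $x$ relies on the Hodge atoms of Katzarkov, Kontsevich, Pantev and Yu \cite{KKPY25}, which are built on the decomposition theorems for quantum cohomology in \cite{Iri23} and \cite{IK23}. Counting atoms gives an additive invariant on which $\LL$ acts as the identity. By weighting the atoms of a variety with its dimension, we deform this to an invariant on which $\LL$ acts as $1+\varepsilon$ with $\varepsilon^2=0$. The term of order $\varepsilon$ detects $x$. We deduce the following consequences.

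\begin{corintro}
Let $k$ be a field of characteristic zero.
\begin{enumerate}
\item The kernel of $\MM_k \to K_0(\Stck_k)$ contains a free abelian group of infinite rank.
\item There are an integer $N$ and open subsets $U_1, U_2 \subset \PP^N_k$ such that $U_1 \times \Gm$ and $U_2 \times \Gm$ are piecewise isomorphic, while $[U_1 \times \mathbb{A}^n] \neq [U_2 \times \mathbb{A}^n]$ in $K_0(\Var_k)$ for all $n \geq 0$.
\end{enumerate}
\end{corintro}

By the theorem, all the classes $\LL^n-1$ and $[\mathrm{GL}_n]$ are zero divisors in $\MM_k$. We do not decide whether the class of a projective space can be a zero divisor over $\CC$.

After fixing notation in Section 2, we construct a general relation and the deformed invariant in Section 3. We combine them in Section 4 to prove Theorem \ref{main}. Corollary \ref{stacks} is derived in Section 5.

\section{Notation}

Throughout, $k$ is a field of characteristic zero. A variety is a reduced separated scheme of finite type over $k$. The ring $K_0(\Var_k)$ is generated by the isomorphism classes of varieties, subject to $[Y] = [Z] + [Y \setminus Z]$ for closed subvarieties $Z \subset Y$. Multiplication is induced by the product of varieties. Two varieties are piecewise isomorphic if they have finite partitions into locally closed subvarieties whose members are pairwise isomorphic. The additive group of $K_0(\Var_k)$ is the group completion of the monoid of varieties up to piecewise isomorphism.

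For a finite group $G$ we write $K_0^G(\Var_k)$ for the ring defined in the same way from quasi-projective $G$-varieties and closed invariant subvarieties. No further relations are imposed. A finite $G$-set $E$ is regarded as a zero-dimensional $G$-variety, and $\ZZ[E]$ is its permutation lattice. The projective space of lines in a vector space $W$ is $\PP(W)$. For a smooth complex projective variety $X$, the sum of its Betti numbers is denoted by $b(X)$.

\section{Preliminaries}
\label{prelim}

This section contains the two tools of the proof. The first produces relations in $K_0(\Var_k)$, and the second shows that certain classes are not zero.

\subsection{Twisted Compactifications of Tori}

Let $G$ be a finite group and $V$ a quasi-projective variety with a free $G$-action. Twisting by $V$ defines a homomorphism of additive groups
$$\tau_V: K_0^G(\Var_k) \to K_0(\Var_k), \qquad [Y] \mapsto [(V \times Y)/G].$$

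\begin{lem}
\label{bundle}
Let $W$ be a representation of $G$ of dimension $a$. Then
$$\tau_V(y \cdot [\PP(W)]) = [a]_{\LL} \cdot \tau_V(y)$$
for all $y \in K_0^G(\Var_k)$.
\end{lem}

\begin{proof}
We may assume $y = [Y]$. The morphism $V \times Y \to (V \times Y)/G$ is an \'etale $G$-torsor. Therefore, $V \times Y \times W$ descends to a vector bundle of rank $a$ on $(V \times Y)/G$. Its projectivization is $(V \times Y \times \PP(W))/G$. The claim follows because vector bundles are locally trivial in the Zariski topology.
\end{proof}

\begin{defi}
Let $E$ be a finite $G$-set with orbits $O_1, \ldots, O_r$. We define
$$\PP_E := \prod_{i=1}^r \PP(k^{O_i}), \qquad P_E(t) := \prod_{i=1}^r \big[\,|O_i|\,\big]_t .$$
The group $G$ acts on $\PP_E$ by permuting coordinates. By $T_E \subset \PP_E$ we denote the open subset on which no coordinate vanishes.
\end{defi}

The invariants $\ZZ[E]^G$ are spanned by the orbit sums. Hence $T_E$ is the split torus with cocharacter lattice $\ZZ[E]/\ZZ[E]^G$, and $G$ acts on it through this lattice. In particular, the $G$-variety $T_E$ depends only on the $G$-module $\ZZ[E]$, whereas its compactification $\PP_E$ depends on $E$.

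\begin{lem}
\label{boundary}
Let $A$ and $B$ be finite $G$-sets that are isomorphic as $H$-sets for every proper subgroup $H \subset G$. Then for every finite $G$-set $E$ we have
$$([A]-[B])\,[\PP_E] = ([A]-[B])\,[T_E] \quad \text{in } K_0^G(\Var_k).$$
\end{lem}

\begin{proof}
The $T_E$-orbits in $\PP_E$ are indexed by the tuples $(S_1, \ldots, S_r)$ of non-empty subsets $S_i \subset O_i$, which record the non-zero coordinates. Let $Y$ be an orbit different from $T_E$, and let $H \subset G$ be the stabilizer of its tuple. Some $S_i$ is different from $O_i$, and $G$ is transitive on $O_i$. Thus $H \neq G$.

The translates of $Y$ are torus orbits of the same dimension. Their union is therefore locally closed and isomorphic to $G \times^H Y$. By assumption there are isomorphisms of $G$-varieties
$$A \times (G \times^H Y) \cong G \times^H (A \times Y) \cong G \times^H (B \times Y) \cong B \times (G \times^H Y).$$
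So $[A]-[B]$ annihilates $[G \times^H Y]$. The class $[\PP_E]-[T_E]$ is a sum of classes of this form.
\end{proof}

\begin{prop}
\label{relation}
Let $A$ and $B$ be as in Lemma \ref{boundary}, and assume that $\ZZ[A] \cong \ZZ[B]$ as $G$-modules. Then
$$\big(P_A(\LL) - P_B(\LL)\big) \cdot \tau_V([A]-[B]) = 0 \quad \text{in } K_0(\Var_k).$$
\end{prop}

\begin{proof}
The $G$-varieties $T_A$ and $T_B$ are isomorphic. Using Lemma \ref{boundary} for $E=A$ and for $E=B$, we get
$$([A]-[B])\,[\PP_A] = ([A]-[B])\,[\PP_B].$$
Now apply $\tau_V$ and use Lemma \ref{bundle} once for each factor of $\PP_A$ and $\PP_B$.
\end{proof}

\subsection{Hodge Atoms}

In this subsection the ground field is $\CC$. Additive invariants can be constructed with the following presentation from \cite[Theorem 3.1 and Remark 3.2]{Bit04}.

\begin{thm}
\label{bittner}
The group $K_0(\Var_{\CC})$ is generated by the isomorphism classes of smooth connected projective varieties, subject only to the relations
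$$[\operatorname{Bl}_Z X] - [D] = [X] - [Z].$$
Here $Z \subsetneq X$ is a smooth connected closed subvariety and $D$ is the exceptional divisor of the blow-up.
\end{thm}

Let $X$ be a smooth connected projective variety. Consider quantum multiplication by the Euler vector field, at a general point of the locus of Hodge classes in the non-archimedean parameter space of the big quantum product. It splits the total cohomology of $X$ into generalized eigenspaces. These give the \textbf{Hodge atoms} of $X$, defined in \cite[Section 5]{KKPY25}. The finite multiset of atoms of $X$ is called its chemical formula and denoted by $\operatorname{CF}(X)$. The dimension of the generalized eigenspace is an invariant of an atom $\alpha$, and we denote it by $\operatorname{rk} \alpha$. We need only the following properties, which are proven in \cite[Section 5]{KKPY25}. The first two rest on \cite{Iri23} and \cite{IK23}, respectively.

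\begin{thm}
\label{atoms}
Let $X$ be a smooth connected complex projective variety.
\begin{enumerate}
\item If $Z \subset X$ is a smooth connected closed subvariety of codimension $c \geq 2$, then $\operatorname{CF}(\operatorname{Bl}_Z X) = \operatorname{CF}(X) + (c-1)\operatorname{CF}(Z)$.
\item If $\mathcal{E}$ is a vector bundle of rank $c$ on $X$, then $\operatorname{CF}(\PP(\mathcal{E})) = c \cdot \operatorname{CF}(X)$.
\item If $K_X$ is nef, then $\operatorname{CF}(X)$ consists of a single atom, whose rank is $b(X)$.
\end{enumerate}
\end{thm}

Let $\mathcal{A}$ be the free module over $\QQ[\varepsilon]/(\varepsilon^2)$ with basis $\langle 1 \rangle, \langle 2 \rangle, \langle 3 \rangle, \ldots$. Counting atoms with their multiplicities, we set
$$a(X) := \sum_{\alpha \in \operatorname{CF}(X)} \langle \operatorname{rk} \alpha \rangle \in \mathcal{A}.$$

\begin{prop}
\label{measure}
There is an additive homomorphism $\mu: \MM_{\CC} \to \mathcal{A}$ such that
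$$\mu([X]) = \Big(1 + \frac{\dim X}{2}\,\varepsilon\Big)\, a(X)$$
for every smooth connected projective variety $X$, and $\mu(\LL y) = (1+\varepsilon)\mu(y)$ for all $y \in \MM_{\CC}$.
\end{prop}

\begin{proof}
We check the relations in Theorem \ref{bittner}. Let $n = \dim X$ and let $c$ be the codimension of $Z$. There is nothing to prove for $c=1$. For $c \geq 2$, parts 1 and 2 of Theorem \ref{atoms} give
\begin{align*}
\mu([\operatorname{Bl}_Z X]) - \mu([X]) - \mu([D])
&= \Big((c-1)\big(1+\tfrac{n}{2}\varepsilon\big) - c\big(1+\tfrac{n-1}{2}\varepsilon\big)\Big)\, a(Z) \\
&= -\big(1+\tfrac{n-c}{2}\varepsilon\big)\, a(Z) = -\mu([Z]).
\end{align*}
Thus $\mu$ is well defined on $K_0(\Var_{\CC})$. Since $\LL[X] = [X \times \PP^1] - [X]$, we obtain
$$\mu(\LL[X]) = \Big(2\big(1+\tfrac{n+1}{2}\varepsilon\big) - \big(1+\tfrac{n}{2}\varepsilon\big)\Big)\, a(X) = (1+\varepsilon)\,\mu([X]).$$
As $1+\varepsilon$ is invertible, $\mu$ extends to $\MM_{\CC}$.
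\end{proof}

\section{The Zero Divisor}
\label{zerodiv}

We now apply Proposition \ref{relation} to the group $G := G_2 \times G_3$ of order $36$. The classes $\theta(C)$ and the polynomials $f$ and $g$ are those of the introduction.

\begin{thm}
\label{main}
Let $k$ be a field of characteristic zero. For $p \in \{2,3\}$ let $C_p$ be a smooth projective geometrically connected curve over $k$ with a faithful action of $G_p$ such that $C_p/G_p$ has genus at least $2$. Then the class
$$x := (\LL-1)\,g(\LL)\,\theta(C_2)\,\theta(C_3)$$
satisfies $(\LL-1)x = 0$ and $x^2=0$ in $K_0(\Var_k)$, and its image in $\MM_k$ has infinite additive order. In particular, $\LL-1$ is a zero divisor both in $K_0(\Var_k)$ and in $\MM_k$.
\end{thm}

The last assertion requires such curves to exist. They do so already over $\QQ$.

\begin{ex}
\label{curves}
The automorphisms $\sigma_2: z \mapsto -z$ and $\sigma_3: z \mapsto 1/(1-z)$ of $\PP^1_{\QQ}$ have orders $2$ and $3$. Thus $G_p = \langle \sigma_p \rangle^2$ acts faithfully on $\PP^1 \times \PP^1$. By L\"uroth's theorem the quotient map is a finite morphism $\pi_p: \PP^1 \times \PP^1 \to \PP^1 \times \PP^1$, of degree $p$ on each factor.

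Fix $d \geq 3$ and let $C_p$ be the preimage under $\pi_p$ of a general curve of bidegree $(d,d)$ over $\QQ$. It is smooth by Bertini's theorem and geometrically connected because it is ample. Its bidegree is $(pd,pd)$, so its genus is $(pd-1)^2$. It meets the locus where the action is free, so $G_p$ acts faithfully on it. Finally, $C_p/G_p$ dominates a curve of genus $(d-1)^2 \geq 4$.
\end{ex}

The proof of the theorem takes three lemmas. Let $A_p$ be the disjoint union of the regular $G_p$-set and $p$ fixed points. Let $B_p$ be the disjoint union of the sets $G_p/K$ for the $p+1$ subgroups $K$ of order $p$. We define the $G$-sets
$$A := (A_2 \times A_3) \sqcup (B_2 \times B_3), \qquad B := (B_2 \times A_3) \sqcup (A_2 \times B_3).$$

\begin{lem}
\label{sets}
The sets $A$ and $B$ are isomorphic as $H$-sets for every proper subgroup $H \subset G$. Moreover, $\ZZ[A] \cong \ZZ[B]$ as $G$-modules.
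\end{lem}

\begin{proof}
Under a subgroup of order $p$, both $A_p$ and $B_p$ consist of $p$ fixed points and $p$ free orbits. Hence they are isomorphic over every proper subgroup of $G_p$. Since $G_2$ and $G_3$ have coprime orders, a proper subgroup of $G$ has the form $H_2 \times H_3$ with $H_p \neq G_p$ for at least one $p$. Exchanging $A_p$ and $B_p$ for this $p$ turns $A$ into $B$. This proves the first claim.

Let $R := \ZZ[1/p][G_p]$. For a subgroup $H \subset G_p$ let $e_H \in R$ be the average of its elements, and put $e := e_{G_p}$. Distinct subgroups $K$, $K'$ of order $p$ satisfy $e_K e_{K'} = e$, and we have $\sum_K e_K = 1 + pe$. Therefore, $e$ and the elements $e_K - e$ are orthogonal idempotents with sum $1$. As $\ZZ[1/p][G_p/K] \cong Re_K$, this shows
$$\ZZ[1/p][A_p] \;\cong\; (Re)^{p+1} \oplus \bigoplus_K R(e_K-e) \;\cong\; \ZZ[1/p][B_p].$$
Clearing denominators, we find $G_p$-linear maps $u_p: \ZZ[A_p] \to \ZZ[B_p]$ and $v_p: \ZZ[B_p] \to \ZZ[A_p]$ such that both compositions are multiplication by a power $m_p$ of $p$. Choose integers $r$, $s$ with $rm_2 + sm_3 = 1$. With respect to the decompositions defining $A$ and $B$, consider the $G$-linear maps
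$$\Phi := \begin{pmatrix} u_2 \otimes 1 & -s\,(1 \otimes v_3) \\ 1 \otimes u_3 & r\,(v_2 \otimes 1) \end{pmatrix}: \ZZ[A] \to \ZZ[B]$$
and
$$\Psi := \begin{pmatrix} r\,(v_2 \otimes 1) & s\,(1 \otimes v_3) \\ -(1 \otimes u_3) & u_2 \otimes 1 \end{pmatrix}: \ZZ[B] \to \ZZ[A].$$
In both $\Psi\Phi$ and $\Phi\Psi$ the diagonal entries are $rm_2+sm_3 = 1$ and the other entries vanish.
\end{proof}

\begin{lem}
\label{poly}
We have $P_A - P_B = f$. Furthermore, $f(t) = (t-1)^2 g(t)$ with $g \in \ZZ[t]$ and $g(1) = 2^{22}\,3^{19}$.
\end{lem}

\begin{proof}
The orbits of $G$ are products of orbits of $G_2$ and $G_3$. The orbit sizes are $4,1,1$ for $A_2$ and $2,2,2$ for $B_2$. They are $9,1,1,1$ for $A_3$ and $3,3,3,3$ for $B_3$. This gives the following table.

\begin{center}
\begin{tabular}{l|ccccc|cccc}
 & \multicolumn{5}{c|}{$A$} & \multicolumn{4}{c}{$B$} \\
\hline
Orbit size & $36$ & $9$ & $6$ & $4$ & $1$ & $18$ & $12$ & $3$ & $2$ \\
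Number of orbits & $1$ & $2$ & $12$ & $3$ & $6$ & $3$ & $4$ & $8$ & $9$
\end{tabular}
\end{center}

The first claim follows. Each of the two sets has $144$ elements and $24$ orbits, and in both cases the product of the orbit sizes is $2^{20}3^{18}$. The sum of the squares of the orbit sizes is $1944$ for $A$ and $1656$ for $B$. Substituting $t = \exp(z)$, we have
$$[a]_t = a \exp\Big(\frac{a-1}{2}z\Big)\Big(1 + \frac{a^2-1}{24}z^2 + O(z^4)\Big).$$
Multiplying over all orbits yields
$$f(\exp(z)) = 2^{20}3^{18}\exp(60z)\Big(\frac{1944-1656}{24}z^2 + O(z^4)\Big) = 2^{22}3^{19}z^2 + O(z^3).$$
Thus $f$ is divisible by the monic polynomial $(t-1)^2$, and the quotient takes the value $2^{22}3^{19}$ at $t=1$.
\end{proof}

Let $V_p \subset C_p$ be the open subset on which $G_p$ acts freely. Then $G$ acts freely on $V := V_2 \times V_3$.

\begin{lem}
\label{twist}
We have $\tau_V([A]-[B]) = \theta(C_2)\,\theta(C_3)$.
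\end{lem}

\begin{proof}
By definition, $[A]-[B] = ([A_2]-[B_2])([A_3]-[B_3])$. For subgroups $H_p \subset G_p$ the twist of $G_2/H_2 \times G_3/H_3$ by $V$ is $V_2/H_2 \times V_3/H_3$. Hence $\tau_V([A]-[B]) = \theta(V_2)\theta(V_3)$, and it remains to show $\theta(V_p) = \theta(C_p)$.

In characteristic zero, taking the quotient by a finite group commutes with passing to closed invariant subvarieties. So $\theta$ is additive. The stabilizer of a geometric point of $C_p$ acts faithfully on its tangent line and is therefore cyclic. Consequently, $C_p \setminus V_p$ is the disjoint union of the fixed loci of the subgroups of order $p$, each of which is $G_p$-invariant. Let $F$ be the fixed locus of such a subgroup $K_0$. Then $F/K_0 = F$, while $F/K = F/G_p$ for the other $p$ subgroups $K$ of order $p$. This gives $\theta(F) = 0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
By Lemma \ref{sets} we can apply Proposition \ref{relation}. In view of Lemmas \ref{poly} and \ref{twist}, it says
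$$(\LL-1)\,x = f(\LL)\,\theta(C_2)\,\theta(C_3) = 0.$$
Since $x$ is a multiple of $\LL-1$, we also get $x^2=0$.

Assume that $m\LL^n x = 0$ in $K_0(\Var_k)$ for some $m \geq 1$ and $n \geq 0$. This equation is a consequence of finitely many isomorphisms and defining relations. These, the two curves and their group actions are defined over a finitely generated subfield of $k$. Embedding this subfield into $\CC$ and extending scalars, we may assume $k = \CC$.

Expand
$$\theta(C_2)\,\theta(C_3) = \sum_i n_i\,[S_i],$$
where each $S_i$ has the form $C_2/H_2 \times C_3/H_3$. All the curves $C_p/H_p$ are smooth and dominate $C_p/G_p$, so they have genus at least $2$. Hence $K_{S_i}$ is ample, and $a(S_i) = \langle b(S_i) \rangle$ by part 3 of Theorem \ref{atoms}. Proposition \ref{measure} now gives
\begin{equation}
\label{value}
\mu(x) = \varepsilon\, g(1+\varepsilon) \sum_i n_i\,(1+\varepsilon)\,\langle b(S_i) \rangle = 2^{22}3^{19}\,\varepsilon \sum_i n_i\,\langle b(S_i) \rangle.
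\end{equation}
A product of curves of genera $\gamma$ and $\gamma'$ has total Betti number $(2\gamma+2)(2\gamma'+2)$. By the Riemann--Hurwitz formula, $C_p/H_p$ has smaller genus than $C_p$ whenever $H_p$ is non-trivial. Thus $C_2 \times C_3$ has strictly larger total Betti number than all other terms, and its coefficient is $1$. It follows that $\mu(x) \neq 0$. This contradicts $m(1+\varepsilon)^n\mu(x) = 0$.

The last assertion follows by taking the curves of Example \ref{curves}.
\end{proof}

\begin{ex}
For $d=3$ the curves in Example \ref{curves} have genera $25$ and $64$. The total Betti number of their product is $52 \cdot 130 = 6760$. Hence the coefficient of $\langle 6760 \rangle$ in $\mu(x)$ is $2^{22}3^{19}\varepsilon$.
\end{ex}

\section{Stacks and Piecewise Isomorphisms}
\label{applications}

The ring $K_0(\Stck_k)$ is generated by the classes of algebraic stacks of finite type over $k$ with affine stabilizers. Besides additivity for closed substacks, one imposes that a vector bundle of rank $n$ over a stack $\mathcal{Y}$ has class $\LL^n[\mathcal{Y}]$. Its structure is described in \cite[Theorem 1.2]{Eke09}.

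\begin{thm}
\label{ekedahl}
The natural homomorphism identifies $K_0(\Stck_k)$ with the localization of $K_0(\Var_k)$ at $\LL$ and at all $\LL^n-1$ for $n \geq 1$.
\end{thm}

\begin{cor}
\label{stacks}
Let $k$ be a field of characteristic zero.
\begin{enumerate}
\item The kernel of $\MM_k \to K_0(\Stck_k)$ contains a free abelian group of infinite rank.
\item There are an integer $N$ and open subsets $U_1, U_2 \subset \PP^N_k$ such that $U_1 \times \Gm$ and $U_2 \times \Gm$ are piecewise isomorphic, while $[U_1 \times \mathbb{A}^n] \neq [U_2 \times \mathbb{A}^n]$ in $K_0(\Var_k)$ for all $n \geq 0$.
\end{enumerate}
\end{cor}

\begin{proof}
For $d \geq 3$ let $x_d$ be the class of Theorem \ref{main} for the curves in Example \ref{curves}. It is killed by $\LL-1$, so it vanishes in $K_0(\Stck_k)$ by Theorem \ref{ekedahl}. As in the proof of Theorem \ref{main}, a linear relation among the $x_d$ in $\MM_k$ would give the same relation in $\MM_{\CC}$. By \eqref{value}, the largest $n$ for which $\langle n \rangle$ occurs in $\mu(x_d)$ is
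$$\big(2(2d-1)^2+2\big)\big(2(3d-1)^2+2\big).$$
This number is strictly increasing in $d$. Therefore, the $x_d$ are linearly independent over $\ZZ$, which proves part 1.

For part 2 let $x := x_3$. Since $\LL = [\PP^1]-1$, we can write $x = [X]-[Y]$ for projective, possibly disconnected, varieties $X$ and $Y$. The equation $[X \times \Gm] = [Y \times \Gm]$ means that there is a variety $W$ for which $(X \times \Gm) \sqcup W$ and $(Y \times \Gm) \sqcup W$ are piecewise isomorphic. After cutting $W$ into pieces, we may assume that it is affine. Let $\overline{W}$ be a projective closure of $W$. Choose a closed embedding of $X \sqcup Y \sqcup \overline{W}$ into some $\PP^N$, and put
$$U_1 := \PP^N \setminus Y, \qquad U_2 := \PP^N \setminus X.$$
Then $U_1 \times \Gm$ is partitioned into $X \times \Gm$, the subvariety $W \times \{1\}$ and a constructible remainder. Likewise, $U_2 \times \Gm$ is partitioned into $Y \times \Gm$, the subvariety $W \times \{1\}$ and the same remainder. So the two are piecewise isomorphic. On the other hand,
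$$[U_1 \times \mathbb{A}^n] - [U_2 \times \mathbb{A}^n] = \LL^n x,$$
which is not zero by Theorem \ref{main}.
\end{proof}

\end{document}
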